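\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{quest}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Rot}{\operatorname{Rot}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\CC}{\mathbb C}
\newcommand{\cone}{\mathcal C}
\newcommand{\tO}{\widetilde O}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title{Random versus deterministic exponents on the sphere:\\ removing the noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f_\eps$ be the twist of strength $\eps$ on the $2$-sphere. Ledrappier, Shub,
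Sim\'o and Wilkinson compared the mean $\Lambda(\eps)$ of the Lyapunov exponents of the
maps $gf_\eps$, $g\in SO(3)$, with the exponent $R(\eps)$ of their random products.
They proved that the two agree as $\eps\to\infty$ once each map is perturbed by noise
that is not too small.

We show that no noise is needed: $\Lambda(\eps)=R(\eps)+O(\eps^{-2/3+\gamma})$ for every
$\gamma>0$, and the same estimate holds uniformly in the size of the noise. For each
single rotation $g$ that tilts the axis of the twist through an angle
$\beta\in(0,\pi)$, the metric entropy of $gf_\eps$ is
$\log(\pi\eps\sin\beta)-1+O(\eps^{-1+\gamma})$, and the exponents are nonzero outside
a set of area $O(\eps^{-1+\gamma})$. For small $\eps$, the entropy of every member of
the family is at most $\exp(-c/\sqrt\eps)$.
\end{abstract}

\section{Introduction}

When an area-preserving map stretches strongly, computer pictures show a chaotic sea
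covering almost all of the surface, and the measured exponent is close to that of a
random product of similar maps. In this paper we prove both statements for the family
of diffeomorphisms of the sphere studied by Ledrappier, Shub, Sim\'o and Wilkinson
\cite{LSSW}.

Let $S^2$ be the unit sphere, $\mu$ its normalized area and $e$ its north pole. The
twist $f_\eps$ rotates a point $x$ about $e$ through the angle $\pi\eps(1+\ip ex)$. The
family consists of the maps $gf_\eps$ with $g\in SO(3)$; in physics they are known as
kicked tops \cite{HKS}. The {\em tilt} of $g$ is $s(g)=|e\times ge|$. Write
$\lambda_1(x,h)$ for the largest Lyapunov exponent of a map $h$ at $x$, and put
\[
\lambda(h)=\int_{S^2}\lambda_1(x,h)\,d\mu(x),\qquad
\Lambda(\eps)=\int_{SO(3)}\lambda(gf_\eps)\,dg .
\]
By Pesin's formula \cite{Pe}, $\lambda(h)$ is the metric entropy of $h$.

Given a probability measure $\nu$ on $SO(3)$, we may instead compose maps $g_jf_\eps$
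with the $g_j$ independent of law $\nu$. Let $R(\nu,\eps)$ be the mean of the largest
exponent of this process. Haar measure gives the {\em random exponent} $R(\eps)$, and
\cite[\S\S5--6]{LSSW}
\begin{equation}\label{e=R}
R(\eps)=\int_0^{1/2}\log\bigl(1+(2\pi\eps x(1-x))^2\bigr)\,dx
=\log(2\pi\eps)-2+O(1/\eps).
\end{equation}
To interpolate, let $U_\delta$ be the set of rotations of angle at most $\delta$, and
let $\nu_{g,\delta}$ be normalized Haar measure on $U_\delta g$. The {\em diffused
exponent} is $R(\eps,\delta)=\int R(\nu_{g,\delta},\eps)\,dg$. For $\delta=0$ we take
$\nu_{g,0}$ to be the Dirac mass at $g$, so that $R(\eps,0)=\Lambda(\eps)$.

The following question of \cite{BPSW,LSSW} was suggested by results on families of
matrices \cite{DS,AB}.

\begin{quest}\label{Q}
Is $\Lambda(\eps)\ge CR(\eps)$ for some $C>0$? Can one take $C=1$?
\end{quest}

Two rigorous results bearing on it are obtained in \cite[\S\S7--8]{LSSW}. For small
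$\eps$ the answer is no, because $\Lambda(\eps)=O(\eps^3)$ while
$R(\eps)\asymp\eps^2$. For large $\eps$,
\begin{equation}\label{e=old}
|R(\eps,\delta)-R(\eps)|\le C\delta^{-11}\eps^{-1/2}\log\eps .
\end{equation}
This is informative only when $\delta\gg\eps^{-1/22}$. To our knowledge, even
$\Lambda(\eps)>0$ has not been proved for any $\eps$. Our main result removes $\delta$
from \eqref{e=old} and improves the power of $\eps$.

\begin{theorem}\label{t=main}
For every $\gamma>0$ there is $C_\gamma$ such that, for all $\eps\ge1$ and all
$\delta\ge0$,
\[
|R(\eps,\delta)-R(\eps)|\le C_\gamma\,\eps^{-2/3+\gamma}.
\]
In particular $\Lambda(\eps)=R(\eps)+O(\eps^{-2/3+\gamma})$.
\end{theorem}

So for large $\eps$ the inequality of Question~\ref{Q} holds with any $C<1$, and with
no $C>1$. We do not decide the case $C=1$. The averaging over $g$ is not essential:

\begin{theorem}\label{t=single}
For every $\gamma>0$ there is $\eps_0$ such that, if $\eps\ge\eps_0$ and
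$s(g)\ge\eps^{-1/3+\gamma}$, then
\[
\bigl|\lambda(gf_\eps)-\log(\pi\eps s(g))+1\bigr|\le\frac{\eps^{-1+\gamma}}{s(g)},
\qquad
\mu\bigl\{x:\lambda_1(x,gf_\eps)<\tfrac14\log\eps\bigr\}\le\frac{\eps^{-1+\gamma}}{s(g)}.
\]
\end{theorem}

If $s(g)=0$ then $gf_\eps$ is integrable. Every other rotation therefore gives positive
entropy for all large $\eps$, and any elliptic islands have small total area. The value
$\log(\pi\eps s(g))-1$ is the one predicted by treating successive phases as
independent; compare \cite{CT}.

For small $\eps$, the experiments in \cite{LSSW} indicate that $\Lambda(\eps)$ is
exponentially small. We prove such a bound for every member of the family.

\begin{theorem}\label{t=small}
There is $c>0$ such that $\lambda(gf_\eps)\le\exp(-c/\sqrt\eps)$ for all sufficiently
small $\eps$ and all $g\in SO(3)$.
\end{theorem}

The closest results since \cite{LSSW} concern the standard map with a large parameter
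$k$. Blumenthal, Xue and Young \cite{BXY} obtained exponents of order $\log k$ under
extremely small noise. Berger and Turaev \cite{BT} obtained positive entropy after a
smooth perturbation. In 2026 a preprint of OpenAI \cite{OAI} proved that the
unperturbed map has positive entropy. Slijep\v{c}evi\'c \cite{Sl} then showed that
the entropy is $\log k+O(1)$, and that the exponent is of order $\log k$ outside a set
of area $O(1/\log k)$. These results do not cover the sphere family, and an error $O(1)$
would not show that $\Lambda(\eps)-R(\eps)$ tends to zero.

Our strategy for large $\eps$ comes from \cite{OAI}. One measures the deficit of a
product of derivatives from maximal growth, and proves two estimates: long products of
nearly maximal growth rarely cancel, and losses of growth on the two sides of a
hyperbolic stretch are nearly independent. Propositions~\ref{p=cancel} and
\ref{p=product} are our versions of these. The plan of the first is also taken from
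\cite{OAI}: regular times in the sense of Pliss, a local test at matched scales, and
repeated exclusion as in \cite{BC}. Closing the argument by a quadratic inequality at a
fixed parameter is an idea of \cite{Sl}.

There are three new ingredients. A short covering argument replaces the balance across
scales of \cite{OAI,Sl}; its starting error is the probability of a near tangency, which
is a negative power of $\eps$ rather than $1/\log\eps$. Cancellations are excluded by a
residue computation, which uses that all the twists turn the same way. Finally, both
estimates are proved for twists about an arbitrary sequence of axes, and this gives the
uniformity in $\delta$. No result of \cite{OAI,Sl} is used in the proofs.

Section~\ref{S=back} sets up notation, and Section~\ref{S=small} proves
Theorem~\ref{t=small}. Section~\ref{S=frame} contains the distortion estimates needed in
Section~\ref{S=large}, where Theorems~\ref{t=main} and \ref{t=single} are proved.

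\section{Background on products of twists}\label{S=back}

Put $K=\pi\eps$. For a unit vector $a$, let $\Rot(a,\theta)$ be the rotation about $a$
through $\theta$, and let
\[
T_a(p)=\Rot\bigl(a,K\ip ap\bigr)p .
\]
With the scalar product extended bilinearly, $T_a$ is an entire map of $\CC^3$. We have
$gf_\eps=g'T_e$, where $g'=g\Rot(e,K)$ has the same tilt as $g$.

Let $(g_j)_{j\in\mathbb Z}$ be independent of law $\nu$, let $x_0$ be independent of
them and of law $\mu$, and let $x_j=g_jf_\eps(x_{j-1})$. Put $G_0=I$,
$G_j=G_{j-1}(g_j')^{-1}$, $p_j=G_jx_j$ and $e_j=G_{j-1}e$. Then
\[
p_j=T_j(p_{j-1}),\qquad T_j:=T_{e_j},\qquad s_j:=|e_j\times e_{j+1}|=s(g_j).
\]
Up to a common rotation, the process $(e_j,p_j)$ is stationary. Given the axes, each
$p_j$ has law $\mu$. The sequences $(e_j)_{j\le0}$ and $(e_j)_{j\ge1}$ are independent.
We write $\PP$ and $\EE$ for probability and expectation, and call the integers
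{\em sites}. The derivative of the map $p_a\mapsto p_b$ of the sphere is $A_{a,b}$.

Since $T_a^{-1}(p)=-T_a(-p)$, the points $-p_{-j}$ form an orbit for the axes
$e_{1-j}$, with the same $K$. We call this {\em time reversal}.

Fix the axes, with all $s_j>0$, and put
\[
c_j=\ip{e_j}{e_{j+1}},\quad z_j=\ip{e_j}{p_j}=\ip{e_j}{p_{j-1}},\quad
r_j=\sqrt{1-z_j^2},\quad Y_j=\ip{p_j}{e_j\times e_{j+1}} .
\]
Then $|r_{j+1}-r_j|\le s_j$ and $|Y_j|\le r_jr_{j+1}$. Let $\psi_j$ be the longitude of
$p_j$ about $e_j$, measured from $e_{j+1}$. Let $\phi_j$ be the longitude of $p_{j-1}$
about $e_j$, measured from $e_{j-1}$. Then
\[
\psi_j=\phi_j+Kz_j+\text{const},\qquad z_{j+1}=c_jz_j+s_jr_j\cos\psi_j,\qquad
Y_j=s_jr_j\sin\psi_j,
\]
and the area form is $\Omega=d\psi_j\wedge dz_j$. Differentiating this formula for
$z_{j+1}$ and the similar one for $z_{j-1}$ gives
\begin{equation}\label{e=diff}
dz_{j+1}=B_j\,dz_j-Y_j\,d\psi_j,\qquad dz_{j-1}=B_j^*\,dz_j+Y_{j-1}\,d\phi_j,
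\end{equation}
where $B_j=c_j-s_jz_j\cos\psi_j/r_j$ and $|B_j|,|B_j^*|\le2/r_j$. In particular
$dz_j\wedge dz_{j+1}=Y_j\Omega$. These forms are applied to tangent vectors at any time
by transporting the vectors along the orbit.

Let $\cone_j$ be the cone $|dz_j|\le|dz_{j+1}|$. By \eqref{e=diff}, on $\cone_{j-1}$,
\begin{equation}\label{e=cone}
\begin{split}
d\psi_j&=K\,dz_j\Bigl(1+O\Bigl(\frac1{K|Y_{j-1}|r_j}\Bigr)\Bigr),\\
dz_{j+1}&=-KY_j\,dz_j\Bigl(1+O\Bigl(\frac1{K|Y_{j-1}|r_j}+\frac1{K|Y_j|r_j}\Bigr)\Bigr).
\end{split}
\end{equation}
So $\cone_{j-1}$ is mapped into $\cone_j$ when $\kappa_{j-1}$ and $\kappa_j$ are large,
where
\[
\kappa_j=K|Y_j|\min(r_j,r_{j+1}).
\]

Finally, a finite family of intervals has a subfamily with the same union that covers
no point more than twice. This gives the usual {\em maximal inequality}: if $Z$ is a
stationary random set of sites, the probability that $0$ lies in an interval on which
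$Z$ has density at least $\theta$ is at most $2\,\PP(0\in Z)/\theta$.

\section{The case of small $\eps$}\label{S=small}

We approximate a power of $gf_\eps$ by a flow, as in Neishtadt's theorem \cite{Ne},
using the interpolating vector field of Gelfreich and Vieiro \cite{GV}. No twist
condition is needed.

\begin{proof}[Proof of Theorem~\ref{t=small}]
By Dirichlet's theorem there is $1\le q\le\eps^{-1/2}$ such that $(g')^q$ is within
$C\sqrt\eps$ of the identity. Rotations preserve the Hermitian norm, and $T_e$ moves
the points of the ball $|x|\le6$ of $\CC^3$ by at most $C\eps$. Hence
$G=(gf_\eps)^q$ has the form $\id+V$, with $|V|\le h:=C\sqrt\eps$ on $|x|\le5$. It is
enough to bound $\lambda(G)$.

\step{Step 1: an almost invariant vector field.}
Let $n=\lfloor1/(8h)\rfloor$. For complex $|t|\le2$ put
\[
\Delta_tf=f\circ(\id+tV)-f,\qquad L_t=\sum_{k=1}^n\frac{(-1)^{k-1}}k\Delta_t^k,
\qquad X_t=L_t\id .
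\]
By Cauchy's estimate, $\Delta_t$ at least halves the supremum of a holomorphic function
if the radius of the ball is reduced by $1/n$. So for $f$ bounded on $|x|\le5$, the
function $L_tf-df\cdot X_t$ is bounded on $S^2$, uniformly in $t$. It vanishes to order
$n+1$ at $t=0$, because the formal logarithm of a substitution operator is a
derivation. By the Schwarz lemma it is $O(2^{-n})$ at $t=1$.

Put $y=2^{-n/14}$. Taking $f=G$ and $f=\ip xx$, we find that $dG\cdot X_1-X_1\circ G$
and $\ip x{X_1}$ are $O(y^{14})$ on $S^2$. For $k\ge2$ we have
$|\Delta_1^k\id|=|\Delta_1(\Delta_1^{k-2}V)|\le C2^{-k}h|V|$ pointwise on $S^2$, so
$|X_1-V|\le|V|/2$. The tangential part $X$ of $X_1$ thus satisfies
\[
|dG\cdot X-X\circ G|\le Cy^{14},\qquad |V|\le2|X|+Cy^{14}.
\]

\step{Step 2: a metric that is almost preserved.}
Let $Z\subset S^2$ be the set where $|X|\le5y^3$ and the derivative of $V$ along $S^2$
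has norm greater than $y$. On a disc of radius $cy$ about a point of $Z$, some component
of $V$ has derivative at least $cy$ along a family of parallel curves. Since
$|V|\le Cy^3$ on $Z$, the set $Z$ fills at most a proportion $Cy$ of the disc. Hence
$\mu(Z)\le Cy$.

By averaging, choose $u\in[y^3,2y^3]$ such that $Z'=\{\,||X|-u|\le Cy^4\}$ has measure
$O(y)$. Outside $Z\cup Z'$, the numbers $|X|$ and $|X\circ G|$ lie on the same side of
$u$. Use the round metric where $|X|<u$. Elsewhere declare the frame
$(X,\ y^7X^\perp/|X|^2)$ orthonormal. Between two such frames $dG$ has determinant one,
first column $(1+O(y^{11}),O(y^7))$, and upper right entry $O(y^7/u^2)=O(y)$.

Thus $\|dG\|\le1+Cy$ outside $Z\cup Z'$, and $\|dG\|\le y^{-C}$ everywhere. It follows
that $\lambda(G)\le\int\log\|dG\|\,d\mu\le Cy\log(1/y)$.
\end{proof}

\section{A framework for strong twists}\label{S=frame}

From now on we fix $0<\gamma<1/10$ and assume
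\begin{equation}\label{e=standing}
0<s_j\le s\ \text{ for all } j,\qquad K^{-1/3+\gamma}\le s\le1 .
\end{equation}
The number $K$ is always large in terms of the constants already chosen, and $o(1)$
refers to $K\to\infty$. All estimates are uniform in $s$ and in the axes. In this
section the axes are fixed and $C,c>0$ are absolute constants.

\subsection{Adapted norms and the deficit}

At time $j$ we give $\CC^3$ the norm
\[
\|v\|_j^2=K^2\bigl(|\ip{e_j}v|^2+|\ip{e_{j+1}}v|^2+s^2|v|^2\bigr),
\]
omitting the subscript when the time is clear. Both $\|v\|_{j-1}$ and $\|v\|_j$ are
comparable to $K(|\ip{e_j}v|+s|v|)$. Put
\[
\rho_j=\bigl(s^2+r_j^2+r_{j+1}^2+Y_j^2/s^2\bigr)^{1/2},\qquad
M_j=C_0Ks\rho_j,\qquad t_j=\frac{|Y_j|}{s\rho_j}\le1,
\]
with $C_0$ a large absolute constant. The area element of $\|\cdot\|_j$ on the tangent
plane at $p_j$ is $K^2s\rho_j\Omega$. The function $\rho_j$ is $2$-Lipschitz in $p_j$,
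and $\rho_j\asymp s+r_j\asymp s+r_{j+1}$. Hence $M_j\asymp M_{j+1}$ and
$K^{1/3}\le M_j\le CK$.

If $y\in\CC^3$ and $\|y\|_{j-1}\le2$, then $T_j(p_{j-1}+y)-p_j$ has component
$\ip{e_j}y$ along $e_j$, and its other component has length at most $C(r_j+|y|)$. Its
norm is therefore at most $CKs\rho_j$. By Cauchy's estimates we can fix $C_0$ so that,
on $\CC^3$,
\begin{equation}\label{e=taylor}
\|dT_j(p_{j-1})\|\le M_j,\qquad
\|T_j(p_{j-1}+y)-p_j-dT_j(p_{j-1})y\|\le M_j\|y\|^2\quad(\|y\|\le1).
\end{equation}
Explicitly,
\begin{equation}\label{e=dT}
dT_j(p_{j-1})v=\Rot(e_j,Kz_j)v+K\ip{e_j}v\,e_j\times p_j .
\end{equation}
Since $\ip{e_{j+1}}{e_j\times p_j}=-Y_j$, this gives
\begin{equation}\label{e=twostep}
\|A_{j-1,j}v\|\le C\|v\|+CM_jK|dz_j(v)|,\qquad
\|A_{j-1,j+1}\|\le CM_j(1+t_jM_j).
\end{equation}
A tangent vector $v$ at $p_j$ equals
$(dz_j(v)\,e_{j+1}\times p_j-dz_{j+1}(v)\,e_j\times p_j)/Y_j$. Therefore
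\begin{equation}\label{e=coords}
t_j\|v\|_j\le CK\max\bigl(|dz_j(v)|,|dz_{j+1}(v)|\bigr).
\end{equation}

For $a\le b$ let $\Pi_{a,b}=M_{a+1}\cdots M_b$, and define the {\em deficit}
\[
D(a,b)=\log_K\frac{\Pi_{a,b}}{\|A_{a,b}\|}\ge0 .
\]
In our norms $|\det A_{a,b}|=M_b/M_a$, so $\|A_{b,a}\|=\|A_{a,b}\|M_a/M_b$. It follows
that $D$, like $M_j$, $t_j$ and $\kappa_j$, is preserved by time reversal, and that
$\|A_{j+1,j}\|\le M_j$. The deficit is superadditive, and {\em adding one site at either
end of $[a,b]$ increases it by at most $3$}.

\subsection{Orbits with small deficit}

\begin{lemma}\label{l=contract}
Let $0<\eta\le1/50$, and suppose $D(0,j)\le\eta j$ for $1\le j\le b$. Write
$\Pi_j=\Pi_{0,j}$.
\begin{enumerate}
\item[(a)] If $v$ is a unit tangent vector with $\|A_{0,b}v\|\le K^{3\eta b}/\Pi_b$,
then $\|A_{0,j}v\|\le K^{7\eta j}/\Pi_j$ for $0\le j\le b$. This applies to the vector
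most contracted by $A_{0,b}$.
\item[(b)] $\|A_{j,b}\|\le K^{9\eta j}\|A_{0,b}\|/\Pi_j$ for $1\le j\le b$.
\end{enumerate}
\end{lemma}

\begin{proof}
The singular values of $A_{0,j}$ are $\|A_{0,j}\|\ge K^{-\eta j}\Pi_j$ and
$1/\|A_{j,0}\|\le K^{2\eta j}/\Pi_j$. Let $\xi_j$ be its most contracted unit vector.
Since $\|A_{0,j}\xi_{j+1}\|\le M_j/\|A_{j+1,0}\|$, the sine of the angle between $\xi_j$
and $\xi_{j+1}$ is at most $K^{6\eta j}/\Pi_j^2$. For $v$ and $\xi_b$ it is at most
$K^{4\eta b}/\Pi_b^2$. Summing, for $v$ and $\xi_j$ it is at most
$3K^{6\eta j}/\Pi_j^2$, which gives (a).

For (b), let $u$ be a unit vector orthogonal to $v=\xi_b$. The vectors $A_{0,j}u$ and
$A_{0,j}v$ span the area $M_j/M_0\ge K^{-\eta j}$. So a unit vector at time $j$ is
$\alpha A_{0,j}u+\beta A_{0,j}v$ with $|\alpha|\le K^{8\eta j}/\Pi_j$ and
$|\beta|\le K^{\eta j}\Pi_j$. Now apply $A_{j,b}$, and use
$\|A_{0,b}\|\|A_{b,0}\|\ge K^{-3\eta b}\Pi_b^2\ge K^{-3\eta j}\Pi_j^2$.
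\end{proof}

We record one consequence. Let $a<j$, suppose that $t_j\ge K^{-1/10}$ and
$D(i,j)\le(j-i)/50$ for $a\le i<j$, and let $w$ be the unit vector most contracted by
$A_{j,a}$. By (a) and time reversal, $K|dz_j(w)|\le\|A_{j,j-1}w\|\le K^{7/50-1/3}$. Hence,
by \eqref{e=coords},
\begin{equation}\label{e=incone}
w\in\cone_j,\qquad K|dz_{j+1}(w)|\ge ct_j .
\end{equation}

\begin{lemma}\label{l=curve}
Let $p_0(\tau)=\Rot(e_*,\tau)p_0$, where $e_*$ is a unit vector with
$|e_*\times p_0|\ge c$. Put $u_j(\tau)=p_j'(\tau)$ and $u_j=u_j(0)$. Suppose that
$n\ge1$, $H\ge1$, $0<\eta\le1/10$ and
\[
\|u_j\|\le HK^{\eta(n-j)}\|u_n\|/\Pi_{j,n}\qquad(0\le j\le n).
\]
Let $\tau_*=M_n/(H^2K^{3\eta}\|u_n\|)$. Then for complex $|\tau|\le\tau_*$,
\[
\|u_j(\tau)-u_j\|\le\frac{|\tau|}{\tau_*}\|u_j\|\qquad(0\le j\le n).
\]
\end{lemma}

\begin{proof}
Let $|\tau|\le2\tau_*$. Put $\theta=|\tau|\|u_n\|/M_n$, $y_j=p_j(\tau)-p_j$ and
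$\beta_j=HK^{\eta(n-j)}\theta M_n/\Pi_{j,n}$. Then $\|\tau u_j\|\le\beta_j$, and
$\beta_j\le1/2$ for $j<n$. Since $\|u_0\|\ge cK^{2/3}$, we have
$\|y_0-\tau u_0\|\le CK|\tau|^2\le\beta_0^2$.

Suppose $\|y_j\|\le2\beta_j$ for $j<k$. By \eqref{e=taylor},
\[
\Pi_{k,n}\|y_k-\tau u_k\|\le5\sum_{j<n}\Pi_{j,n}\beta_j^2\le10H^2K^{2\eta}\theta^2M_n
=10K^{-\eta}\frac{|\tau|^2}{\tau_*}\|u_n\|.
\]
This is at most $\Pi_{k,n}\beta_k$, so the induction continues up to $k=n$. As
$\|u_n\|\le\Pi_{k,n}\|u_k\|$, we get
$\|y_k-\tau u_k\|\le10K^{-\eta}|\tau|^2\|u_k\|/\tau_*$. Now apply Cauchy's estimate.
\end{proof}

The next lemma provides stable curves for a finite time. For a unit vector $e_*$ and
$b\ge1$, consider the area-preserving flow
\begin{equation}\label{e=flow}
\Psi_\tau=(T_b\cdots T_1)^{-1}\circ\Rot(e_*,\tau)\circ(T_b\cdots T_1),
\end{equation}
and let $X$ be its generator.

\begin{lemma}\label{l=leaf}
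Let $1/b\le\eta\le1/100$. Suppose that $t_0\ge K^{-\eta}$ and $D(0,j)\le\eta j$ for
$1\le j\le b$. Then $e_*$ can be chosen among the three coordinate vectors so that the
following holds at each point $\hat p_0=\Psi_\tau p_0$ with
$|\tau|\le K^{-25\eta}M_0/\|X(p_0)\|$.
\begin{enumerate}
\item[(a)] The deficits of $\hat p_0$ satisfy $|\hat D(0,j)-D(0,j)|\le1$ for $j\le b$.
\item[(b)] $2|dz_1(X)|\le|dz_0(X)|$ and $K|dz_0(X)|\ge cK^{-\eta}\|X(p_0)\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $e_*$ to maximize $\|A_{b,0}(e_*\times p_b)\|$. Then $|e_*\times p_b|\ge c$, and
$A_{b,0}$ expands this vector by at least $K^{-1}\|A_{b,0}\|$. So
Lemma~\ref{l=contract}(a) applies to the direction of $X(p_0)$, and its images satisfy
$\|X_j\|\le K^{7\eta j}\|X_0\|/\Pi_j$. Apply Lemma~\ref{l=curve} in reversed time, with
$H=1$ and $8\eta$ in place of $\eta$. Along $\hat p$ the images of $X$ satisfy
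$\|\hat X_j-X_j\|\le K^{-\eta}\|X_j\|$. The numbers $\beta_j=\|\hat p_j-p_j\|/M_j$
therefore obey
\[
\beta_0\le2K^{-25\eta},\qquad \beta_j\le K^{-j/4}\quad(1\le j\le b).
\]
Since $|\hat p_j-p_j|\le C\beta_j\rho_j$, we have $\hat M_j/M_j=1+O(\beta_j)$ and
$\hat t_0\ge t_0/2$. Also $K|dz_1(\hat X_0)|\le2\|X_1\|\le K^{-1/4}\|X_0\|$, so (b)
follows from \eqref{e=coords}.

For (a), let $w_j$ be the images of a unit vector tangent at $\hat p_0$, and let
$\bar w_j$ be the $\|\cdot\|_j$-orthogonal projection of $w_j$ to the tangent plane at
$p_j$. There is a vector $\mathbf n$ with $\ip{p_j}{\mathbf n}=1$ and
$\|\mathbf n\|_j\le CKs/\rho_j$: take $p_j$ if $r_j<s$, and $(p_j-z_je_j)/r_j^2$
otherwise. Moreover
\[
|\ip{p_j}{w_j}|=|\ip{p_j-\hat p_j}{w_j}|\le\beta_jM_j\|w_j\|/(Ks)^2 .
\]
Hence $\|w_j-\bar w_j\|\le C\beta_j\|w_j\|$. By \eqref{e=dT}, the derivatives of $T_j$ at
$\hat p_{j-1}$ and $p_{j-1}$ differ by at most $C\beta_jM_j$. As
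$\|w_{j-1}\|\le2\Pi_{j-1}$, we obtain
$\|\bar w_j-A_{j-1,j}\bar w_{j-1}\|\le C(\beta_{j-1}+\beta_j)\Pi_j$.
Lemma~\ref{l=contract}(b), with $k\le b$ in place of $b$, now gives
\[
\|\bar w_k-A_{0,k}\bar w_0\|\le C\|A_{0,k}\|\sum_{j=1}^kK^{9\eta j}(\beta_{j-1}+\beta_j)
=o(1)\|A_{0,k}\|.
\]
Thus $\|\hat A_{0,k}\|=(1+o(1))\|A_{0,k}\|$. The same holds for the products of the
$M_j$, and (a) follows.
\end{proof}

\section{The case of large $\eps$}\label{S=large}

Both of our results for large $\eps$ follow from one statement about random products.

\begin{theorem}\label{t=general}
Let $0<\gamma<1/10$ and $C_1\ge1$, and let $K=\pi\eps$ be sufficiently large. Let
$K^{-1/3+\gamma}\le s\le1$. Suppose that $s(g)\le s$ for $\nu$-almost every $g$, and
that
\begin{equation}\label{e=nu}
\nu\{g:s(g)\le ys\}\le C_1y^2\qquad(y>0).
\end{equation}
Then
\[
\Bigl|R(\nu,\eps)-\int\log(Ks(g))\,d\nu(g)+1\Bigr|\le\frac{K^\gamma}{Ks},
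\]
and the largest exponent is at least $\frac14\log K$ outside an event of probability at
most $K^\gamma/(Ks)$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{t=main} and \ref{t=single}]
We may assume $\gamma<1/10$, and $\eps$ large. Theorem~\ref{t=single} is the case of a
Dirac mass.

For Theorem~\ref{t=main}, take $\delta\le\pi$, $\nu=\nu_{g,\delta}$ and
$s=\min(1,s(g)+\delta)$. If $\delta\le s(g)/2$, all tilts lie in $[s/3,s]$. Otherwise
$s\le3\delta$, and for $u$ uniform in $U_\delta$ the law of $uge$ has density at most
$C\delta^{-2}$. In both cases \eqref{e=nu} holds with an absolute constant.

Now integrate over $g$. The average of the $\nu_{g,\delta}$ is Haar measure, and
\[
\int\log s(g)\,dg=\log2-1,\qquad\int\frac{dg}{s(g)}<\infty .
\]
The $g$ with $s<K^{-1/3+\gamma}$ have measure at most $K^{-2/3+2\gamma}$. They
contribute $O(K^{-2/3+2\gamma}\log K)$ to each of the two integrals being compared.
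Hence $R(\eps,\delta)=\log(2K)-2+O(K^{-2/3+3\gamma})$. Compare this with \eqref{e=R}
and rename $\gamma$.
\end{proof}

\subsection{Slow intervals are rare}

We prove Theorem~\ref{t=general} from three propositions, which are established in the
following subsections. Constants are chosen in this order:
\[
\eta_2=\tfrac1{100},\qquad \eta_1,\qquad \eta_0=\tfrac{\eta_1}{10},\qquad
\iota=\tfrac{\eta_0}8,\qquad k_0,\qquad L=\lceil2k_0/\eta_0\rceil,\qquad n_0 .
\]
Here $\eta_1$ comes from Proposition~\ref{p=cancel}, $k_0$ comes from
Proposition~\ref{p=quiet}, and $n_0$ is a large even integer. Multiplicative constants
may now depend on these choices and on $C_1$. Put $\vartheta=K^{\gamma/2}/(Ks)$.

A site $j$ is {\em critical} if $\kappa_j<K^{\gamma/4}$, and {\em bad} if
$t_j<K^{-\iota}$. It is {\em quiet} if $[j-n_0,j+n_0]$ contains no critical site and at
most $k_0$ bad sites. It is {\em clean} if it is quiet and $[j-L,j+L]$ contains no bad
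site.

For an interval $I=[a,b]$ put $n(I)=b-a+n_0$. We say that $I$ is {\em $\eta$-slow} if
$D(a,b)>\eta\,n(I)$. Let $q(\eta,N)$ be the probability that $0$ lies in an $\eta$-slow
interval with $b-a\le N$. Let $E_N$ be the event that $0$ is clean and that $[a,0]$ and
$[0,b]$ are $\eta_1$-slow for some $-N\le a\le0\le b\le N$.

\begin{prop}\label{p=quiet}
There is $k_0$, depending only on $\iota$ and $\gamma$, such that for each $n_0$ and all
large $K$ we have $\PP(0\text{ is not quiet})\le\vartheta$. Moreover
$\EE\min(1,1/\kappa_0)\le\vartheta$.
\end{prop}

\begin{prop}\label{p=product}
For every $N$, $\ \PP(E_N)\le K^\gamma s^{-2}\,q(\eta_0,N)^2$.
\end{prop}

\begin{prop}\label{p=cancel}
There are $\eta_1\in(0,\gamma/100]$, $c>0$ and $n_*$, depending only on $\gamma$, with
the following property. For any axes satisfying \eqref{e=standing}, if $n\ge n_*$,
$a\le0\le b$ and $b-a\le n$, then
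\[
\mu\{p_0:\ D(a,0)+D(0,b)\le5\eta_1n,\ \ D(a,b)>\eta_2n\}\le K^{-cn}.
\]
\end{prop}

We need two facts about clean sites. Suppose $[a,b]$ contains no critical site. The
vector $e_a\times p_a$ lies in $\cone_a$ and has norm at most $CM_a$. By \eqref{e=cone},
its image at time $b$ has norm at least $K|dz_{b+1}|\ge\prod_{j=a}^b(K|Y_j|/2)$. Hence
\[
D(a,b)\le\sum_{j=a}^b\log_K(C/t_j)\le2\iota(b-a+1)+\#\{\text{bad sites in }[a,b]\}.
\]
By the choice of $\iota$ and $L$,
\begin{equation}\label{e=clean}
D(j-i,j),\ D(j,j+i)\le\eta_0i\qquad\text{if $j$ is clean and } i\le n_0 .
\end{equation}
Next, among $n_0/2$ consecutive sites at most $k_0(2L+1)$ are quiet but not clean. So,
for $n_0$ large,
\begin{equation}\label{e=count}
\text{an interval $I$ contains at most $\eta_0^2\,n(I)$ sites that are quiet but not clean.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t=general}]\mbox{}

\step{Step 1:
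$q(\eta_2,N)\le C\vartheta+CK^\gamma s^{-2}q(\eta_0,N)^2$.}
Let $I=[a,b]$ be $\eta_2$-slow with $b-a\le N$, and put $n=n(I)$. Say that $I$
{\em cancels} if $D(a,j)+D(j,b)\le5\eta_1n$ for some $j\in I$. By
Proposition~\ref{p=cancel} and stationarity, $0$ lies in such an interval with
probability at most $\sum_{n\ge n_0}n^3K^{-cn}\le\vartheta$.

Suppose that $I$ does not cancel. Let $j^-$ be the last site of $I$ with
$D(a,j^-)\le\eta_1n$, and $j^+$ the first with $D(j^+,b)\le\eta_1n$. Since
$D(j^-,b)\le\eta_1n+3\max(j^+-j^-,0)$, we must have $j^+-j^->\eta_1n$. For each $j$
strictly between $j^-$ and $j^+$, both $[a,j]$ and $[j,b]$ are $\eta_1$-slow. By
\eqref{e=count}, at least $\eta_1n/2$ of these sites either are not quiet or satisfy the
translate of $E_N$. Now apply the maximal inequality and Propositions~\ref{p=quiet} and
\ref{p=product}.

\step{Step 2: $q(\eta_0,N)\le C\,q(\eta_2,N)+C\vartheta$.}
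Let $I=[a,b]$ be $\eta_0$-slow with $b-a\le N$. Call $j\in(a,b)$ {\em safe} if it is
clean and lies in no $\eta_2$-slow interval of length at most $N$. By \eqref{e=clean},
a safe site has $D(i,j)\le2\eta_2(j-i)$ for $a\le i<j$.

The vector $w$ of \eqref{e=incone} spans the image of the direction most expanded by
$A_{a,j}$. By \eqref{e=incone} and \eqref{e=cone},
$\|A_{j,j+1}w\|\ge K|dz_{j+2}(w)|\ge c\,t_jt_{j+1}M_{j+1}$. Therefore
$D(a,j+1)-D(a,j)\le3\iota$ at a safe site. At any other site the increment is at most
$3$.

Since $D(a,b)>8\iota\,n(I)$, at least $\eta_0n(I)/5$ sites of $I$ are not safe. By
\eqref{e=count}, at least $\eta_0n(I)/10$ sites either are not quiet or lie in an
$\eta_2$-slow interval of length at most $N$. Apply the maximal inequality again.

\step{Step 3: induction on $N$.}
Removing an endpoint from an $\eta_2$-slow interval leaves an $\eta_0$-slow one. Hence
$q(\eta_2,N+1)\le q(\eta_0,N)$. So the numbers $q_N=q(\eta_0,N)$ satisfy, with a constant
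$C\ge1$ independent of $N$ and $K$,
\[
q_0=0,\qquad q_{N+1}\le C(q_N+\vartheta),\qquad
q_N\le C\vartheta+CK^\gamma s^{-2}q_N^2 .
\]
By \eqref{e=standing}, $K^\gamma s^{-2}\vartheta\le K^{-3\gamma/2}$. If
$q_N\le2C\vartheta$, the second inequality gives $q_{N+1}\le3C^2\vartheta$, and the
third improves this to $q_{N+1}\le2C\vartheta$. We conclude that $0$ lies in an
$\eta_0$-slow interval, of any length, with probability at most $2C\vartheta$.

\step{Step 4: the exponent.}
Let $\mathcal S$ be the event that every site of $[-n_0,0]$ is quiet and lies in no
$\eta_0$-slow interval. Its complement has probability $O(\vartheta)$. On $\mathcal S$
we have $D(0,n)\le\eta_0(n+n_0)$ for all $n$, so the largest exponent is at least
$(\frac13-\eta_0)\log K$. This proves the second assertion.

On the invariant event $\mathcal H$ where the exponent is positive, Oseledets' theorem
gives an invariant unstable direction $E^u_j$. It is the limit, as $a\to-\infty$, of the
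directions most contracted by $A_{j,a}$. On $\mathcal S$, by \eqref{e=count}, there is a
clean site $j\in[-n_0,-1]$. By \eqref{e=clean} and \eqref{e=incone},
$E^u_j\subset\cone_j$. By \eqref{e=cone} the same holds at the sites $-1$ and $0$.

For $v\in E^u_j$, put $|v|_j^*=K|dz_{j+1}(v)|$ if $j$ is not critical and
$E^u_j\subset\cone_j$, and put $|v|_j^*=\|v\|_j$ otherwise. By \eqref{e=coords} this norm
is within a factor $CK$ of $\|v\|_j$. So the function
\[
\chi=\log\bigl(|A_{-1,0}v|_0^*/|v|_{-1}^*\bigr),\qquad 0\ne v\in E^u_{-1},
\]
is $O(\log K)$, and Birkhoff's theorem gives
$R(\nu,\eps)=\int_{\mathcal H}\chi\,d\PP$. On $\mathcal S$, by \eqref{e=cone},
\[
\chi=\log(K|Y_0|)+O(1/\kappa_{-1}+1/\kappa_0).
\]
The variable $Y_0/s_0$ is uniform on $[-1,1]$ and independent of $s_0$. With
\eqref{e=nu}, this shows that the integral of $|\log(K|Y_0|)|$ over the complement of
$\mathcal S$ is $O(\vartheta\log K)$. Using Proposition~\ref{p=quiet} we obtain
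\[
R(\nu,\eps)=\EE\log(K|Y_0|)+O(\vartheta\log K)
=\int\log(Ks(g))\,d\nu-1+O(\vartheta\log K).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{p=quiet}}

Given the axes, $z_0$ and $\psi_0$ are independent and uniform, and
$|Y_0|r_0=s_0r_0^2|\sin\psi_0|$. There is a similar formula for $|Y_0|r_1$, and
$\EE(1/s_0)\le C/s$ by \eqref{e=nu}. Hence
\[
\PP(\kappa_0\le y)\le\frac{Cy\log K}{Ks}\qquad(y\ge1).
\]
This gives the second assertion. It also shows that $[a,b]=[-n_0,n_0]$ contains a
critical site with probability $o(\vartheta)$.

We have $t_j=(s_j/s)(r_j/\rho_j)|\sin\psi_j|$ and $r_j\ge s_{j-1}|\sin\psi_{j-1}|$. So if
$j$ is bad, then one of $i=j-1,j$ satisfies $s_i<K^{-\iota/5}s$ or
$|\sin\psi_i|<K^{-\iota/5}$. If $[a,b]$ has more than $k_0$ bad sites, one of these two
inequalities holds for at least $k_0/4$ indices of $[a,b]$. For the first inequality this
has probability at most $CK^{-\iota k_0/10}$, by \eqref{e=nu} and independence.

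For the second, fix the axes and consider orbits with no critical site in $[a,b]$. Sort
them by the dyadic intervals containing $r_j$ and $|\sin\psi_j|$, for $a\le j\le b$.
There are at most $(\log K)^C$ classes. In a given class,
$|\sin\psi_j|\asymp\alpha_j$ and $|Y_j|\asymp y_j$ for fixed numbers $\alpha_j,y_j$.

Take a circle $z_a=\text{const}$, parametrized by $\psi_a$, and impose the conditions of
the class in the order $\psi_a,r_{a+1},\psi_{a+1},\dots$. Once the condition on $\psi_j$
is imposed, we are left with arcs tangent to $\cone_j$. On each of them $\psi_j$ is
monotone with range $O(\alpha_j)$, and $|z_{j+1}'|\asymp y_j|\psi_j'|$. The condition on
$r_{j+1}$ leaves at most two subarcs of each arc. On these,
$\psi_{j+1}'=(1+o(1))Kz_{j+1}'$ by \eqref{e=cone}, so $\psi_{j+1}$ has range
$O(K\alpha_jy_j)$. The condition on $\psi_{j+1}$ then leaves at most
$C(1+K\alpha_jy_j)$ subarcs, and by \eqref{e=cone} these have the same properties at the
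next site.

At the end $|\psi_b'|\ge c\prod_{a\le j<b}Ky_j$. So the class has measure at most
\[
C\prod_{a\le j<b}\frac{1+K\alpha_jy_j}{Ky_j}
\le C\prod_{a\le j<b}\bigl(\alpha_j+K^{-\gamma/4}\bigr)\le CK^{-(k_0/4-1)\iota/5}.
\]
If $k_0\ge50/\iota$, both alternatives have probability $o(1/K)$. \qed

\subsection{Proof of Proposition~\ref{p=product}}

Fix the axes. Let $V^+$ be the set of $p_0$ for which $[1,b]$ is $\eta_0$-slow for some
$b\le N$, and let $V^-$ be its analogue in reversed time. We shall show that
\begin{equation}\label{e=prod}
\mu(E_N)\le K^\gamma s^{-2}\mu(V^+)\mu(V^-).
\end{equation}
The two factors depend only on $(e_j)_{j\ge1}$ and on $(e_j)_{j\le0}$ respectively. They
are therefore independent, and each has expectation at most $q(\eta_0,N)$. So
\eqref{e=prod} implies the proposition.

\step{Step 1: a stopping time.}
Starting from $n_0$, define $n_{k+1}=\lceil(1+\eta_1/10)n_k\rceil$. Then
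$n_{k+1}-n_k\le\eta_1n_k/6$. Put $\Phi_k=D(0,n_k)/n_k$. For
$\theta\in[\eta_1/4,\eta_1/2]$, and for $k\ge1$ with $n_k\le N$, let
\[
V_k^+=\{\Phi_i\le\theta+1/n_i\text{ for all }i<k,\quad\Phi_k>\theta-1/n_k\}.
\]
For $n_0$ large, $V_k^+\subset V^+$. A point of $V_k^+\cap V_l^+$ with $k<l$ has
$|\Phi_k-\theta|\le1/n_k$. So, on average over $\theta$, a point of $V^+$ belongs to at
most $1+(8/\eta_1)\sum_k1/n_k\le2$ of these sets. Fix $\theta$ such that
$\sum_k\mu(V_k^+)\le2\mu(V^+)$. Define $V_l^-$ in the same way in reversed time.

Let $p\in E_N$. By \eqref{e=clean} we have $\Phi_0\le\eta_0$, and the slow interval
$[0,b]$ has $b>n_0$. At the last $n_k\le b$ we have $\Phi_k>\eta_1/2$. Let $k$ be the
first index with $\Phi_k>\theta$. Then $k\ge1$, $n_k\le N$, and $D(0,j)\le\eta_1j$ for all
$j\le n_k$.

Lemma~\ref{l=leaf}, with $\eta=\eta_1$ and $b=n_k$, gives a flow $\Psi^+$ of the form
\eqref{e=flow}, with generator $X^+$, such that
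\[
\Psi^+_\tau p\in V_k^+\qquad\text{for }
|\tau|\le\tau^+(p):=K^{-25\eta_1}M_0/\|X^+(p)\|.
\]
In reversed time we obtain $l$, $\Psi^-$, $X^-$ and $\tau^-(p)$. For $X^-$, part (b) of
the lemma holds with $z_0$ and $z_1$ exchanged.

\step{Step 2: a change of variables.}
Let $E\subset E_N$ be the set of points with given $k$, $l$ and given choices of the two
coordinate vectors. The flows are then fixed. Consider the map
\[
(p,\tau,\sigma)\longmapsto(\Psi^+_\tau p,\Psi^-_\sigma p)\in V_k^+\times V_l^-,
\qquad p\in E,\quad|\tau|\le\tau^+(p),\quad|\sigma|\le\tau^-(p).
\]
It is injective. Indeed, suppose that $(p',\tau',\sigma')$ has the same image. Then $p$
and $p'$ are joined by a segment of a $\Psi^+$-orbit on which $z_0$ is strictly monotone
and $|dz_1|\le|dz_0|/2$. They are also joined by a segment of a $\Psi^-$-orbit on which
$z_1$ is strictly monotone and $|dz_0|\le|dz_1|/2$. So $z_0$ and $z_1$ agree at $p$ and
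$p'$, and both segments are trivial.

The flows preserve area and their own generators. So the Jacobian of the map is that of
$(v,\dot\tau,\dot\sigma)\mapsto(v+\dot\tau X^+,v+\dot\sigma X^-)$, namely
$|\Omega(X^+,X^-)|$ at $p$. By Lemma~\ref{l=leaf}(b),
\[
|\Omega(X^+,X^-)|=\frac{|dz_0\wedge dz_1(X^+,X^-)|}{|Y_0|}
\ge\frac{cK^{-2\eta_1}\|X^+\|\|X^-\|}{K^2s\rho_0}.
\]
Multiplying by $4\tau^+\tau^-$ gives at least
$cK^{-52\eta_1}s\rho_0\ge cK^{-52\eta_1}s^2$. Hence
$\mu(E)\le CK^{52\eta_1}s^{-2}\mu(V_k^+)\mu(V_l^-)$. Summing over $k$, $l$ and the nine
pairs of vectors proves \eqref{e=prod}. \qed

\subsection{Proof of Proposition~\ref{p=cancel}}

A cancellation forces the past and future stable directions to have almost the same
slope. Along a transversal circle, each slope is a sum of oscillating terms of increasing
frequency. We show that at each frequency the terms can cancel only on a small set.

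Put $\zeta=\gamma/10$. Choose $\eta$ to be a small multiple of $\zeta$, and then $\eta_1$
a small multiple of $\eta$. We write $x\lesssim y$, or $x=\tO(y)$, if
$|x|\le K^{C\eta}y$, and $x\approx y$ if $x\lesssim y\lesssim x$. Every constant $C$ in an
exponent is absolute. The constant $c$ in $K^{-c}$ may depend on $\gamma$.

\step{Step 1: slopes.}
Fix five unit vectors, any three of which are independent. A linear map on $\mathbb R^3$
attains a definite fraction of its norm on at least three of them. So for each $p_0$,
one of them, $e_*$, has the property that $u_0=e_*\times p_0$ satisfies
\[
|u_0|\ge c,\qquad\|A_{0,b}u_0\|\ge K^{-1}\|A_{0,b}\|\|u_0\|,\qquad
\|A_{0,a}u_0\|\ge K^{-1}\|A_{0,a}\|\|u_0\|.
\]
Let $\tau$ and $x$ be the longitude and height of $p_0$ with respect to $e_*$, so that
$\Omega=d\tau\wedge dx$. By Fubini's theorem we may fix $e_*$ and $x$. We must then bound
the set $W$ of those $\tau$ where these inequalities and those of the proposition hold.
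A prime denotes $\partial_\tau$.

Put $u_j=p_j'$ and $w_j=\partial_xp_j$. Define $m_j$ by requiring $w_j-m_ju_j$ to be
$\|\cdot\|_j$-orthogonal to $u_j$. Computing the area spanned by $u_j$ and $w_j$, and then
transporting $w_i-m_iu_i$ to time $j$, we get
\begin{equation}\label{e=slopes}
\|w_j-m_ju_j\|\le\frac{KM_j}{\|u_j\|},\qquad
|m_i-m_j|\le\frac{KM_i\|A_{i,j}\|}{\|u_i\|\|u_j\|}.
\end{equation}
On $W$ this gives $|m_a-m_b|\le K^{5-(\eta_2-5\eta_1)n}\le K^{-\eta_2n/2}$. Also
$D(a,b)\le D(a,0)+3b$, so $b\ge\eta_2n/4$ and $\|u_b\|\ge K^{\eta_2n/15}$. The same bound
holds for $\|u_a\|$.

We regard $p_0,\dots,p_b$ and the time reversal of $p_a,\dots,p_0$ as two forward orbits,
the {\em arms}. An {\em index} is a time $j\ge1$ on one of the arms, and its quantities
are computed in that arm. Time reversal replaces $(\tau,x)$ by $(\tau+\pi,-x)$, so it
changes the sign of slopes. The final slopes $m^+,m^-$ of the two arms thus satisfy
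\begin{equation}\label{e=match}
|m^++m^-|\le K^{-\eta_2n/2}\qquad\text{on }W .
\end{equation}

\step{Step 2: levels.}
For $\tau\in W$, the numbers $\log_K(M_j\|u_{j-1}\|/\|u_j\|)$ are nonnegative, and their
sum over an arm is at most $6\eta_1n$. Call $j$ {\em regular} if their mean over every
interval of indices of that arm containing $j$ is at most $\eta$. By the covering
property in Section~\ref{S=back}, each arm has at most $12\eta_1n/\eta$ irregular indices.

The {\em level} of $j$ is the integer part of $\frac1{100}\log_K\|u_j\|$. Let
$k_*=\lfloor\eta_2n/2000\rfloor$. For $1\le k\le k_*$, let $W_k\subset W$ be the set where
all indices of level $k$ are regular. For $\eta_1$ small, each point of $W$ lies in at
least $k_*/2$ of the $W_k$.

Put $\ell_k=K^{-100k}$. At level $k$, call a set $Z$ {\em sparse} if each of its points is
the centre of an interval $J$, with $K^{-90}\ell_k\le|J|\le\ell_k$, in which the
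$\ell_{k+1}$-neighbourhood of $Z$ has measure at most $K^{-c}|J|$.

\begin{claim}\label{c=sparse}
Each $W_k$ is the union of a bounded number of sparse sets.
\end{claim}

Assume the claim, and let $I$ be an interval of length $\ell_k$. Cover each sparse part of
$W_k\cap I$ by middle halves of intervals $J$, with total length $O(\ell_k)$. We see that
$W_k\cap I$ is covered by intervals of length $\ell_{k+1}$ with total length at most
$CK^{-c}\ell_k$. Going through the levels in turn, an intersection of at least $k_*/2$ of
the $W_k$ has measure at most $C^{k_*}K^{-ck_*/2}$. There are at most $2^{k_*}$ such
intersections, and the proposition follows. It remains to prove the claim.

\step{Step 3: the slope at one frequency.}
Fix $k$ and $\tau_0\in W_k$. Call $j$ {\em central} if
$100k+20\le\log_K\|u_j\|\le100k+80$. One step changes $\log_K\|u_j\|$ by at most $1+o(1)$,
so the indices within distance $10$ of a central one have level $k$ and are regular. Two
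regular indices $i<j$ of the same arm satisfy $\|u_j\|\ge K^{(j-i)/4}\|u_i\|$. So indices
of level $k$ on one arm differ by at most $400$, and their values of $M_j$ are
comparable.

Put $\omega_i=Kz_i'$. Let $j$ be central, $M=M_j$ and $\rho=\rho_j$. For $|i-j|\le5$,
regularity and \eqref{e=twostep} give $\|u_i\|\approx M\|u_{i-1}\|$,
$|\omega_i|\approx\|u_{i-1}\|$ and $t_i\approx1$. The last relation implies
\begin{equation}\label{e=sizes}
s_i\approx s,\qquad r_i\approx\rho,\qquad|\sin\psi_i|\approx1,\qquad
|Y_i|\approx M/K,\qquad|B_i|\lesssim1 .
\end{equation}

Apply Lemma~\ref{l=curve} at time $j-1$. It gives a complex disc $\Delta_j$ about
$\tau_0$, of radius $\approx M/|\omega_j|$, with the following properties. On $\Delta_j$
the quantities $u_{j-1}$ and $\omega_j$ have relative variation $o(1)$, and $p_{j-1}$
moves by $o(r_j)$. In particular $\phi_j$ is holomorphic there. More precisely, since
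$|\phi_j'|\le C\|u_{j-1}\|/(Ksr_j)$,
\begin{equation}\label{e=freq}
\frac{\omega_j(\tau)}{\omega_j(\tau_0)}=1+\tO\Bigl(\frac{|\omega_j||\tau-\tau_0|}M\Bigr),
\qquad\psi_j'=\omega_j\bigl(1+\tO(1/M)\bigr)\qquad\text{on }\Delta_j .
\end{equation}
At every other point of $W_k\cap\Delta_j$ the indices near $j$ still have level $k$, so
the estimates of the preceding paragraph hold there too.

For a function $f$, let $\sigma(f)=\partial_xf/f'$. Then
\begin{equation}\label{e=bracket}
\sigma(f)-\sigma(\tilde f)=\frac{(d\tilde f\wedge df)/\Omega}{f'\tilde f'} .
\end{equation}
Let $m$ be the final slope of the arm of $j$, and work at a point of $W_k\cap\Delta_j$.
Summing \eqref{e=slopes} over consecutive pairs from $j+1$ on, and using that $j+1$ is
regular, gives $|m-m_{j+1}|\lesssim K/(M^3\omega_j^2)$. Also
\[
|\sigma(z_{j+1})-m_{j+1}|\le\frac{\|w_{j+1}-m_{j+1}u_{j+1}\|}{|\omega_{j+1}|}
\lesssim\frac K{M^2\omega_j^2}.
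\]
By \eqref{e=bracket} and \eqref{e=diff},
$\sigma(z_{j+1})-\sigma(\psi_j)=B_j/(\psi_j'z_{j+1}')$, and
$z_{j+1}'=-Y_j\omega_j(1+\tO(1/M))$. Writing out $-B_j/Y_j$, we obtain on
$W_k\cap\Delta_j$
\begin{equation}\label{e=expansion}
m=\sigma(\psi_j)+\frac1{\omega_j^2}\left(\frac{P_j+Q_j\cos\psi_j}{\sin\psi_j}
+\tO\Bigl(\frac K{M^2}\Bigr)\right),\qquad
P_j=-\frac{c_j}{s_jr_j},\quad Q_j=\frac{z_j}{1-z_j^2}.
\end{equation}
Here $|P_j|,|Q_j|\lesssim K/M\asymp1/(s\rho)$.

We next show that the first term is nearly a polynomial. There is $d=d(\zeta)$ such that,
for some real polynomial $\mathcal P$ of degree less than $d$,
\begin{equation}\label{e=poly}
|\sigma(\psi_j)-\mathcal P|\le K^{-10}\omega_j^{-2}\qquad\text{for real }\tau
\text{ with }|\tau-\tau_0|\le K^{-\zeta/2}M/|\omega_j| .
\end{equation}
For $0\le l<j$, let $f_l$ be the scalar product, for $\|\cdot\|_l$, of $p_l$ with the fixed
vector $u_l(\tau_0)/\|u_l(\tau_0)\|$. Let $f_j=\psi_j$. We write $\sigma(\psi_j)$ as
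$\sigma(f_0)$ plus the differences $\sigma(f_{l+1})-\sigma(f_l)$, and use
\eqref{e=bracket}. The numerator there is $\det(p_l,\nabla f_l,\nabla f_{l+1})$, with both
functions regarded as functions of $p_l$, and this remains valid for complex $\tau$.

For $l\le j-2$, Lemma~\ref{l=curve} applies at time $l+1$ with $H=K^{\eta(j-2-l)}$. On the
disc of radius $K^{-C\eta(j-l)}/\|u_l\|$ it gives $|f_l'|,|f_{l+1}'|\ge\|u_l\|/2$ and
$\|p_l(\tau)-p_l(\tau_0)\|\le1$. So the $l$-th difference is holomorphic there and bounded
by $K^C/\|u_l\|^2$. By \eqref{e=freq}, the last difference is holomorphic on $\Delta_j$ and
bounded by $K^C/\omega_j^2$. The term $\sigma(f_0)$ is bounded by $K^C$ on a disc of radius
$1/K$.

Now $\|u_l\|\le K^{-(j-2-l)/4}\|u_{j-2}\|$ and
$K^{100}\le\|u_{j-2}\|\approx|\omega_j|/M$. For $d\ge3$, Cauchy's estimate and a geometric
sum therefore bound the $d$-th derivative of $\sigma(\psi_j)$, on the interval in
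\eqref{e=poly}, by
\[
C_dK^C\omega_j^{-2}\bigl(K^{C\eta}|\omega_j|/M\bigr)^d .
\]
As $C\eta<\zeta/4$, Taylor's formula gives \eqref{e=poly} for $d$ large.

\step{Step 4: resonant points.}
Call a point of $W_k$ {\em resonant} if there are $\chi\in\{1,4\}$ and central indices
$i,j$, on either arm and possibly equal, such that $1/3\le|\omega_i/\omega_j|\le3$ and
\begin{equation}\label{e=res}
\bigl|\sgn(\omega_j)Q_j+\chi\sgn(\omega_i)Q_i\bigr|\le K^{-\zeta}s/\rho^3,\qquad
\text{where now }\rho=\min(\rho_i,\rho_j).
\end{equation}
Sort the resonant points into boundedly many classes, according to $\chi$, the arms of $i$
and $j$, and their residues modulo $1000$. We show that each class is sparse.

For $\tau_0$ in a class, let $J$ be the real diameter of $\Delta_i\cap\Delta_j$, so that
$|J|\approx Ks\rho/|\omega_j|$. Points of the class in $J$ have the same indices $i,j$, since
indices of level $k$ on one arm differ by at most $400$. On $J$ the signs in \eqref{e=res}
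are constant, and $dQ_j/dz_j\ge r_j^{-4}$. So the function inside the absolute value has
derivative at least
\[
\frac1K\Bigl(\frac{|\omega_j|}{r_j^4}+\frac{|\omega_i|}{r_i^4}\Bigr)
\ge\frac{c|\omega_j|}{K\rho^4}.
\]
The two terms have the same sign because both arms twist in the same direction. The points
of the class in $J$ thus lie in an interval of length $\tO(K^{-\zeta}|J|)$, as required.

\step{Step 5: the other points.}
We show that the nonresonant points of $W_k$ form a sparse set. Let $\tau_0$ be one of them.
Every central index $j$ satisfies, at $\tau_0$,
\begin{equation}\label{e=ampl}
|P_j|+|Q_j|\ge cK^{-\zeta}/(s\rho_j).
\end{equation}
This is clear if $|c_j|\ge1/2$. Otherwise $s\asymp\rho_j\asymp1$, and it follows from the
failure of \eqref{e=res} for $i=j$.

On each arm pick an index with $100k+50\le\log_K\|u_j\|\le100k+52$. Let $j$ be the one with
the smaller $\rho_j$. There are two cases.

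\smallskip\noindent
{\em Case A.} The other arm has a central index $i$ with
$K^{-\zeta}\le|\omega_i/\omega_j|\le K^\zeta$. Exchanging the names if necessary, we assume
$|\omega_i|\le|\omega_j|$.

\smallskip\noindent
{\em Case B.} There is no such index. Then the other arm has a central index $i$ with
$|\omega_{i-1}|<K^{-\zeta}|\omega_j|$ and $|\omega_i|>K^\zeta|\omega_j|$. Also $M_j\le CM_i$.

\smallskip
In both cases put $\xi=|\omega_j|(\tau-\tau_0)$ and $J=\{|\xi|\le1\}$. This interval lies in
the range of \eqref{e=poly} for both $i$ and $j$. With all coefficients evaluated at
$\tau_0$, put
\[
\alpha_l=\frac{\omega_l}{|\omega_j|},\qquad S_l(\xi)=\sin(\psi_l+\alpha_l\xi),\qquad
h_l(\xi)=\frac{P_l+Q_l\cos(\psi_l+\alpha_l\xi)}{\alpha_l^2S_l(\xi)}.
\]
Let $l=j$, or let $l=i$ in Case~A. By \eqref{e=freq}, on $J$ the phase $\psi_l(\tau)$ is
within $\tO(1/M_l)$ of $\psi_l+\alpha_l\xi$, and $z_l$ varies by $\tO(1/K)$. So $P_l$ and
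$Q_l$ vary by $\tO(K/M_l^2)$. By \eqref{e=sizes}, \eqref{e=expansion} and \eqref{e=poly}, the
final slope $m$ of the arm of $l$ satisfies, on $W_k\cap J$,
\[
\omega_j^2m=h_l+\text{polynomial}+\tO\bigl(K/(\alpha_l^2M_l^2)\bigr),\qquad
K/M_l^2\le K^{-3\gamma}s/\rho_l^2 .
\]
In Case~B we use \eqref{e=expansion} for $i$ more crudely: on that arm, $\omega_j^2m$ is a
polynomial plus $\tO(K^{1-2\zeta}/M_i)$. In Case~B we also redefine $h_i=0$ and $S_i=1$.

By \eqref{e=match}, there is a polynomial $\mathcal P$ of degree less than $d$ such that
\[
F:=(h_j+h_i+\mathcal P)S_jS_i\quad\text{satisfies}\quad|F|\le\mathcal E\ \text{ on }W_k\cap J,
\]
where $\mathcal E=K^{3\zeta-3\gamma}s/\rho^2$ in Case~A, with $\rho=\min(\rho_i,\rho_j)$, and
$\mathcal E=K^{-7\zeta/4}/(s\rho_j)$ in Case~B.

The function $F$ solves a linear differential equation with constant coefficients, of order
$8d$, whose characteristic roots have modulus at most $2$. Let $\|F\|$ be the maximum of
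$|F^{(l)}(0)|$ over $l<8d$. By Gronwall's inequality, the jets of $F$ at any two points of
the complex disc $|\xi|\le30$ have comparable size. In particular $F$ and its derivative are
$O(\|F\|)$ there. Also $[-2,2]$ splits into boundedly many intervals, on each of which some
derivative of order less than $8d$ has modulus at least $c\|F\|$. By the elementary sublevel
estimate for such functions,
\[
\bigl|\{\xi\in[-2,2]:|F(\xi)|\le y\|F\|\}\bigr|\le Cy^{1/(8d)}\qquad(0<y<1).
\]
If $\|F\|\ge\mathcal E':=K^{\zeta/2}\mathcal E$, the $\ell_{k+1}$-neighbourhood of
$W_k\cap J$ lies in such a set with $y=CK^{-\zeta/2}$, and we are done. So suppose that
$\|F\|<\mathcal E'$. We derive a contradiction.

At the successive zeros of $S_j$ we have $|F|=|P_j\pm Q_j||S_i|$, with alternating signs. In
Case~B this gives $|P_j|+|Q_j|\le C\mathcal E'$, contrary to \eqref{e=ampl}.

In Case~A it gives two points at distance $2\pi$ where
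\[
|S_i|\le y:=\frac{C\mathcal E'}{|P_j|+|Q_j|}\le K^{-2\gamma};
\]
the last inequality uses \eqref{e=ampl} and $\rho\ge s$. So $2|\alpha_i|$ is within $Cy$ of an
integer. Since $K^{-\zeta}\le|\alpha_i|\le1$, we get $|\alpha_i|=\beta+O(y)$ with
$\beta\in\{1/2,1\}$.

Integrate $h_j+h_i+\mathcal P=F/(S_jS_i)$ around a rectangle
$[\xi_0,\xi_0+4\pi]\times[-1,1]$ in the complex plane. We choose $|\xi_0|\le\pi$ so that the
boundary stays a fixed distance from the zeros of $S_j$ and $S_i$. The integral is
$O(\mathcal E')$. The rectangle contains $4$ zeros of $S_j$ and $4\beta$ zeros of $S_i$, and
the residues of $h_l$ are alternately $(Q_l\pm P_l)/\alpha_l^3$. Therefore
\[
4\sgn(\omega_j)Q_j+4\beta Q_i/\alpha_i^3=O(\mathcal E').
\]
In particular $|Q_i|\le C(|Q_j|+\mathcal E')$, so replacing $|\alpha_i|$ by $\beta$ adds an
error $O(y|Q_i|)=O(\mathcal E')$. We conclude that
\[
\bigl|\sgn(\omega_j)Q_j+\beta^{-2}\sgn(\omega_i)Q_i\bigr|\le C\mathcal E'
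\le K^{-\zeta}s/\rho^3 .
\]
Thus $\tau_0$ is resonant, a contradiction. This proves Claim~\ref{c=sparse} and
Proposition~\ref{p=cancel}, and completes the proof of Theorem~\ref{t=general}. \qed

\section{Discussion}

For strong twists, the mean of the deterministic exponents agrees with the random exponent
up to a negative power of $\eps$. Noise of any size within the family does not change this.
Several questions remain open.

\begin{itemize}
\item The experiments of \cite{LSSW} suggest that $\Lambda(\eps)>R(\eps)$ for large $\eps$.
Theorem~\ref{t=main} does not determine the sign of the difference, so Question~\ref{Q} with
$C=1$ is not settled.

\item The exponent $2/3$ reflects the Haar measure of the tilts below $\eps^{-1/3}$, and we do
not expect it to be optimal. The condition $Ks^3\gg1$ enters both the induction on $N$ and the
residue argument. When $s$ is small the latitude changes slowly along orbits. Reaching the
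natural range $Ks\gg1$ seems to require a version of Proposition~\ref{p=product} that is local
in the latitude, together with a finer form of \eqref{e=expansion}.

\item In \cite{LSSW}, the bound \eqref{e=old} is deduced from an $L^1$ estimate for the density
of an averaged stationary measure on the projective bundle. We have improved the conclusion
about exponents, and make no claim about this density.

\item For small $\eps$, the numerical fit in \cite{LSSW} has the form $\exp(-c/\eps)$, which is
smaller than the bound in Theorem~\ref{t=small}. We have no lower bound on $\Lambda(\eps)$ in
that range.
\end{itemize}

\begin{thebibliography}{LSSW}

\bibitem[AB]{AB} A. Avila and J. Bochi, A formula with some applications to the theory of
Lyapunov exponents, {\em Israel J. Math.} 131 (2002).

\bibitem[BC]{BC} M. Benedicks and L. Carleson, The dynamics of the H\'enon map,
{\em Ann. of Math.} 133 (1991).

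\bibitem[BT]{BT} P. Berger and D. Turaev, On Herman's positive entropy conjecture,
{\em Adv. Math.} 349 (2019); arXiv:1704.02473.

\bibitem[BXY]{BXY} A. Blumenthal, J. Xue and L.-S. Young, Lyapunov exponents for random
perturbations of some area-preserving maps including the standard map, {\em Ann. of Math.}
185 (2017); arXiv:1701.07583.

\bibitem[BPSW]{BPSW} K. Burns, C. Pugh, M. Shub and A. Wilkinson, Recent results about stable
ergodicity, {\em Proc. Sympos. Pure Math.} 69 (2001).

\bibitem[CT]{CT} V. Constantoudis and N. Theodorakopoulos, Lyapunov exponent, stretching
numbers, and islands of stability of the kicked top, {\em Phys. Rev. E} 56 (1997).

\bibitem[DS]{DS} J.-P. Dedieu and M. Shub, On random and mean exponents for unitarily
invariant probability measures on $GL_n(\CC)$, {\em Ast\'erisque} 287 (2003).

\bibitem[GV]{GV} V. Gelfreich and A. Vieiro, On exponentially accurate approximation of a near
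the identity map by an autonomous flow, arXiv:2411.03188.

\bibitem[HKS]{HKS} F. Haake, M. Ku\'s and R. Scharf, Classical and quantum chaos for a kicked
top, {\em Z. Phys. B} 65 (1987).

\bibitem[LSSW]{LSSW} F. Ledrappier, M. Shub, C. Sim\'o and A. Wilkinson, Random versus
deterministic exponents in a rich family of diffeomorphisms, {\em J. Stat. Phys.} 113 (2003);
arXiv:math/0210252.

\bibitem[Ne]{Ne} A. I. Neishtadt, The separation of motions in systems with rapidly rotating
phase, {\em J. Appl. Math. Mech.} 48 (1984).

\bibitem[OAI]{OAI} OpenAI, Positive metric entropy for the standard map at large parameters,
preprint, September 23, 2026, \texttt{github.com/openai/math}.

\bibitem[Pe]{Pe} Ya. B. Pesin, Characteristic Lyapunov exponents and smooth ergodic theory,
{\em Russian Math. Surveys} 32 (1977).

\bibitem[Sl]{Sl} S. Slijep\v{c}evi\'c, Positivity of metric entropy of the standard map at large
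parameters, arXiv:2611.09361.

\end{thebibliography}

\end{document}
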